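# Wannier bases without periodicity: the localization dichotomy in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the gapped Fermi projections, on $\mathbb Z^d$ or $\mathbb R^d$, that have an exponentially localized orthonormal basis. No periodicity or ergodicity is assumed. In dimension three the obstruction is an integer-valued function on $\mathbb R^3$, and vanishing Chern numbers do not suffice. Every time-reversal invariant insulator in dimension at most three has such a basis. We also find the exact decay that forces exponential localization, which disproves the second-moment clause of the localization dichotomy conjecture. The starting point is the curvature operator of Mesland, Rennie and van Suijlekom.

## 1. Introduction

### Setting

A *space over* $Y\subset\mathbb Z^d$ is a separable Hilbert space $\mathcal H=\bigoplus_{n\in Y}\mathcal H_n$. Examples are $\ell^2(\mathbb Z^d;\mathbb C^N)$, and $L^2(\mathbb R^d;\mathbb C^N)$ cut into unit cubes. Let $\chi_F$ be the projection onto the sites in $F$, and let $X=(X_1,\dots,X_d)$ act as $n$ on $\mathcal H_n$.

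An operator $T$ between such spaces has blocks $T_{nm}=\chi_nT\chi_m$. It is *local* if $\|T_{nm}\|\le Ce^{-\beta|n-m|}$ for some $C,\beta>0$.

An *insulator* is a nonzero local orthogonal projection $P$ with $\sup_n\operatorname{tr}P_{nn}<\infty$. This includes the Fermi projections of gapped local lattice Hamiltonians, and all projections on $L^2(\mathbb R^d)$ with kernel $|P(x,y)|\le Ce^{-\beta|x-y|}$.

A *weight* is a nondecreasing unbounded function $G:[0,\infty)\to[1,\infty)$. A *$G$-localized basis* of $P$ is an orthonormal basis $(\psi_a)$ of $\operatorname{Ran}P$, with centres $\gamma_a\in\mathbb Z^d$, such that
$$\sup_a\sum_n G(|n-\gamma_a|)\,\|\chi_n\psi_a\|^2<\infty .$$
It is *exponentially localized* if $G(t)=e^{\alpha t}$ for some $\alpha>0$, and *$s$-localized* if $G(t)=(1+t^2)^s$. Each $\psi_a$ has half its mass within a fixed distance of $\gamma_a$, so the trace bound forces the centres to have bounded multiplicity.

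### Previous results

- **Periodic systems, $d\le3$.** A periodic exponentially localized basis exists exactly when the Chern numbers vanish, in particular under time-reversal symmetry [Pa, BPCMM]. The same holds for periodic $1$-localized bases [MPPT].
- **$d=1$.** An exponentially localized basis always exists [Ki, NN2].
- **$d=2$.** The *localization dichotomy conjecture* [MMMP, MMP] says that three conditions are equivalent: an exponentially localized basis exists; a $1$-localized basis exists; the Chern number vanishes. An $s$-localized basis forces Chern number zero if $s>1$ ([LS1], improving [MMP]). It yields an exponentially localized basis if $s>5/2$ [LS2]. Recently Bols [Bo] proved that the first and third conditions are equivalent on $\mathbb Z^2$.
- **$d\ge3$.** There are necessary conditions in the K-theory of the Roe algebra [LT], valid for $s>d/2$ [RP]. Superpolynomial localization implies exponential localization on the lattice [Bo]. Existence is known for perturbations of periodic systems [NN1] and under additional gap hypotheses on compressed position operators [LSW]. I know of no general existence theorem for $d\ge3$, even with time-reversal symmetry.

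### New results

Let $\sigma_1,\dots,\sigma_d$ be Hermitian Clifford generators on an irreducible module $\mathbb S$, graded if $d$ is even. On $\operatorname{Ran}P\otimes\mathbb S$ put
$$D_x=P\,\sigma\cdot(X-x)\,P,\qquad x\in\mathbb R^d .$$
These operators are self-adjoint with compact resolvent (§3).

Let $\Sigma_k$ be the $k$-skeleton of the tiling of $\mathbb R^d$ by unit cubes centred on $\mathbb Z^d$, with $\Sigma_{-1}=\emptyset$. A *perturbed family* on $\Sigma_k$ is a family $T_x=D_x+W_x$, $x\in\Sigma_k$. Here $W_x$ is self-adjoint, odd if $d$ is even, uniformly bounded, and uniformly norm continuous in $x$. The family is *gapped* if $|T_x|\ge\delta$ for some $\delta>0$ and all $x$.

**Theorem A.** For an insulator $P$ in any dimension $d$, the following are equivalent.

- (a) $P$ has an exponentially localized basis.
- (b) $P$ has a $G$-localized basis for some weight with $\sum_{n\in\mathbb Z^d}1/G(|n|)<\infty$.
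- (c) There is a gapped perturbed family on $\Sigma_{d-2}$.

For $d\le 3$ the criterion becomes numerical. Define the distance from $x$ to the occupied states by
$$\rho(x)=\inf\{\||X-x|\psi\|:\psi\in\operatorname{Ran}P,\ \|\psi\|=1\}.$$
We say $P$ has *no voids* if $\rho$ is bounded. For $d=3$, define the *height function* as the spectral flow
$$h(x)=\operatorname{sf}(D_0,D_x)\in\mathbb Z .$$

**Theorem B.** Let $P$ be an insulator.

1. If $d=3$, then $P$ has an exponentially localized basis if and only if $h$ is bounded and, for some $r$, is constant on $\{\rho>r\}$. If $P$ has no voids, the condition is simply that $h$ is bounded.
2. If $d=2$, then $P$ has such a basis if and only if $P(X_1+iX_2)P$ has index zero on $\operatorname{Ran}P$.

The index in part 2 is the Chern number up to sign; see [MMP, §2] for the index formula in the continuum. So part 2 recovers Bols's theorem and extends it to the continuum.

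**Corollary C.** Let $d\le3$. If some antiunitary operator commutes with the insulator $P$ and with every $\chi_n$, then $P$ has an exponentially localized basis. In particular this holds for the spectral projection onto any bounded isolated part of the spectrum of $-\Delta+V$ on $L^2(\mathbb R^3)$, for any real $V\in L^\infty$.

**Theorem D.** Let $P$ be an insulator with no voids. Let $G$ be a weight with $G(2t)\le CG(t)$ and $\sum_n1/G(|n|)=\infty$. Then, for some integer $L$, $P$ has a $G$-localized basis with exactly one vector centred at each point of $L\mathbb Z^d$.

For every $d\ge2$ there are insulators with no voids and no exponentially localized basis (§7). Hence, among doubling weights, the condition in Theorem A(b) is exactly sharp. In particular, $s$-localization forces exponential localization if and only if $s>d/2$. Landau levels and periodic Chern insulators in the plane have $1$-localized bases, so the second-moment clause of the conjecture is false.

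### Method and credit

Mesland, Rennie and van Suijlekom [MRS] define curvature as the difference $(1\otimes_\nabla T)^2-1\otimes_\nabla T^2$ arising in an unbounded Kasparov product. We apply this to $T=\sigma\cdot(X-x)$ and the Grassmann connection of $P$. The curvature is then bounded and independent of $x$. It confines the low modes of $D_x$ uniformly near $x$, so the family $(D_x)$ has an index class. A localized basis, in turn, gives a flat connection.

Kasparov's Dirac–dual Dirac theorem shows that the index class decides the problem up to adding trivial states. A cancellation theorem then removes those states.

The operator $D_x$ is used numerically in [GWCB] to find Wannier centres. Uniform Roe algebras were applied to disordered phases in [Ku]. The cancellation argument follows the stable-rank method of [Wa, Ri]. Theorem D adapts a construction of Bourgain [Bou]; see also [GM]. For the lowest Landau level, a $1$-localized basis without lattice centres can also be read off from Bourgain's theorem by the Bargmann transform.

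## 2. Local operators

An operator has *propagation at most $r$* if $T_{nm}=0$ for $|n-m|>r$. Call norm limits of bounded finite-propagation operators *approximable*.

By the Schur test, local operators are approximable, preserve $\operatorname{Dom}|X|$, and have bounded commutators with each $X_j$. They are closed under products and adjoints. By the standard Combes–Thomas estimate they are also closed under holomorphic functional calculus.

It follows that if $P$ is a local projection and $T=TP$ is local and bounded below on $\operatorname{Ran}P$, then the polar part
$$V=T(T^*T+1-P)^{-1/2}\tag{1}$$
is local. It satisfies $V^*V=P$ and $\operatorname{Ran}V=\operatorname{Ran}T$.

Write $P\sim Q$ if $V^*V=P$ and $VV^*=Q$ for some approximable $V$. If $P$ and $Q$ are local, then $V$ can be chosen local: take $V'$ of finite propagation with $\|V-V'\|<1$ and apply (1) to $QV'P$.

A space $E=\bigoplus E_n$ is *atomic* if $\sup_n\dim E_n<\infty$. We call its identity an *atomic projection*. The columns of a local unitary $E\to\operatorname{Ran}P$ form an exponentially localized basis, and conversely. Therefore
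$$P\text{ has an exponentially localized basis}\iff P\sim e\text{ for some atomic }e.\tag{2}$$
Moving the basis vectors of an atomic space by a bounded distance does not change its equivalence class.

**Proof of (a)⇔(b) in Theorem A.** Only (b)⇒(a) needs proof. We use an estimate from [RP]. Let $E$ be the atomic space with a basis vector $\delta_a$ at each $\gamma_a$. Put $V\delta_a=\psi_a$ and $V_r\delta_a=\chi_{B(\gamma_a,r)}\psi_a$. By Cauchy–Schwarz and bounded multiplicity,
$$\|(V-V_r)^*\phi\|^2\le C\sum_a\sum_{|n-\gamma_a|>r}\frac{\|\chi_n\phi\|^2}{G(|n-\gamma_a|)}\le C'\|\phi\|^2\sum_{|n|>r}\frac1{G(|n|)} .$$
So $V$ is approximable, and (2) applies. ∎

Call $p$ *reduced over $Y$* if it is a local projection on $\ell^2(Y;\mathbb C^N)$ with $\inf_{y\in Y}\|p_{yy}\|>0$.

**Lemma 1.** Every insulator $P$ is equivalent to a projection that is reduced over some $Y\subset\mathbb Z^d$.

*Proof.* Let $Q_n=1_{(\varepsilon^2,1]}(P_{nn})$, $Q=\bigoplus Q_n$ and $Y=\{n:Q_n\ne0\}$. The ranks of the $Q_n$ are bounded, so $\operatorname{Ran}Q$ embeds site by site in some $\ell^2(Y;\mathbb C^N)$.

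We have $\|\chi_n(1-Q)P\|\le\varepsilon$. The Schur test gives
$$\|(1-Q)P\|\le\sum_n\min(\varepsilon,Ce^{-\beta|n|})<1$$
for small $\varepsilon$. Apply (1) to $T=QP$ and put $p=VV^*\le Q$. Since $\|T\|\le1$, we have $p\ge TT^*=QPQ$. Hence $\|p_{yy}\|\ge\varepsilon^2$ for $y\in Y$. ∎

**Lemma 2.** Let $p$ be reduced over $Y$. There is $s\ge1$ such that every $s$-separated set $Z\subset Y$ admits a local isometry $\ell^2(Z)\to\operatorname{Ran}p$ with range in $\overline{\operatorname{Ran}(p\chi_Z)}$.

*Proof.* Choose unit vectors $v_z$ supported at $z$ with $\langle v_z,pv_z\rangle\ge\varepsilon:=\inf\|p_{yy}\|$. The off-diagonal part of the Gram matrix of $(pv_z)_{z\in Z}$ has norm at most $\sum_{|n|\ge s}Ce^{-\beta|n|}$. For large $s$ this is below $\varepsilon/2$. Apply (1) to $\delta_z\mapsto pv_z$. ∎

## 3. The curvature operator

The operator $\sigma\cdot(X-x)$ is self-adjoint and squares to $|X-x|^2$. Its off-diagonal part with respect to $P$ is bounded, so $D_x$ is self-adjoint on $P\operatorname{Dom}|X|\otimes\mathbb S$.

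The curvature operator of the Grassmann connection [MRS, §3] is
$$R=D_x^2-P|X-x|^2P=P[\sigma\cdot X,P][\sigma\cdot X,P]P .$$
It does not depend on $x$, and $-\kappa^2\le R\le0$ with $\kappa=\|[\sigma\cdot X,P]\|$. We use the corresponding identity of quadratic forms,
$$\|D_x\psi\|^2=\||X-x|\psi\|^2+\langle\psi,R\psi\rangle,\qquad\psi\in\operatorname{Dom}D_x.\tag{3}$$
It follows by splitting $\sigma\cdot(X-x)\psi$ along $P$ and $1-P$.

**Lemma 3.**

- (i) $D_x^2\ge\rho(x)^2-\kappa^2$.
- (ii) For every $\lambda>0$, $\sup_x\operatorname{rank}1_{[-\lambda,\lambda]}(D_x)<\infty$. In particular $D_x$ has compact resolvent.
- (iii) For $t\in\mathbb R$ and $y=x+(t,0,\dots,0)$, we have $\operatorname{dist}(t,\operatorname{spec}D_x)\le\rho(y)$.

*Proof.* Part (i) is immediate from (3).

For (ii), a unit vector $\psi$ in the spectral subspace has $\||X-x|\psi\|^2\le\lambda^2+\kappa^2$. So at least $3/4$ of its mass lies in the ball $F$ of radius $2\sqrt{\lambda^2+\kappa^2}$ about $x$. Summing over an orthonormal basis bounds the rank by $\frac43\dim\mathbb S\cdot\operatorname{tr}(\chi_FP\chi_F)$.

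For (iii), take a unit spinor $\xi$ with $\sigma_1\xi=\xi$. For $\psi\in P\operatorname{Dom}|X|$ we have $(D_x-t)(\psi\otimes\xi)=D_y(\psi\otimes\xi)$. By (3), this has norm at most $\||X-y|\psi\|$. ∎

If $V$ is a local equivalence from $P$ to $Q$, then
$$VD^P_xV^*-D^Q_x=V[\sigma\cdot X,V^*]Q .\tag{4}$$
This connection form is bounded and independent of $x$. So conjugation by $V$ carries perturbed families for $P$ to perturbed families for $Q$.

**Proof of (a)⇒(c).** For an atomic projection, the eigenvalues of $D_x$ have the form $\pm|n-x|$ with $n\in\mathbb Z^d$. Thus $|D_x|\ge\frac12$ on $\Sigma_{d-1}$. Now use (2) and (4). ∎

## 4. Cancellation

Cancellation of projections fails in uniform Roe algebras of positive asymptotic dimension [LW]. The following restricted form holds for every $Y\subset\mathbb Z^d$.

**Proposition 4.** Let $p$ be reduced over $Y$. Suppose $p\oplus e_2\sim e_1$, where $e_1,e_2$ are atomic over $Y$. Then $p$ is equivalent to an atomic projection.

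Fix $k=2\cdot9^d+1$. Write $e_Z$ for the identity of $\ell^2(Z)$, and $e_Z^m$ for the direct sum of $m$ copies. The point of the next lemma is that $k$ does not depend on $Z$.

**Lemma 5.** For any $Z\subset\mathbb Z^d$, every approximable $a:\ell^2(Z)\to\ell^2(Z;\mathbb C^k)$ is a norm limit of finite-propagation operators that are bounded below.

*Proof.* We may assume $a$ has propagation at most a positive integer $r$. Tile $\mathbb Z^d$ by cubes $Q$ of side $r$. Put $w(Q)=|Z\cap Q|$, and discard the cubes of weight zero. A cube has at most $3^d$ neighbours, counting itself.

If some neighbour of $Q$ has weight greater than $2w(Q)$, let $\pi(Q)$ be a neighbour of largest weight. Otherwise let $\pi(Q)=Q$. In both cases, every neighbour of $Q$ has weight at most $2w(\pi(Q))$.

Weights lie in $[1,r^d]$, so iterating $\pi$ reaches a fixed point in at most $d\log_2r$ steps. The basins of the fixed points therefore partition $Z$ into sets $F$ of uniformly bounded diameter.

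Let $F^+$ be the $r$-neighbourhood of $F$ in $Z$. The map $\pi$ preserves each basin and is at most $3^d$-to-one. Summing over the cubes of the basin gives
$$|F^+|\le\sum_Q2\cdot3^d\,w(\pi(Q))\le2\cdot9^d|F|=(k-1)|F| .$$
Since $a^*$ maps $\ell^2(F;\mathbb C^k)$ into $\ell^2(F^+)$, its kernel there has dimension at least $|F|$. Choose an isometry $b_F$ from $\ell^2(F)$ into this kernel.

Then $b=\bigoplus b_F$ is an isometry of finite propagation with $a^*b=0$. Hence $(a+\delta b)^*(a+\delta b)\ge\delta^2$ for every $\delta>0$. ∎

**Lemma 6.** Let $p,p_0,q$ be approximable projections with $p\sim p_0\oplus e_Z^k$. If $p\oplus e_Z^m\sim q\oplus e_Z^m$ for some $m$, then $p\sim q$.

*Proof.* By induction we may take $m=1$. We may also assume $p=p_0\oplus e_Z^k$. The equivalence provides an approximable isometry
$$w=(w_0,w_1,w_2):\ell^2(Z)\to\operatorname{Ran}p_0\oplus\ell^2(Z;\mathbb C^k)\oplus\ell^2(Z)$$
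with $(p\oplus e_Z)-ww^*\sim q$.

By Lemma 5, choose $w_1'$ of finite propagation and bounded below, with $\|w_1'-w_1\|<1$. The piecewise linear path
$$(w_0,w_1,w_2)\to(w_0,w_1',w_2)\to(0,w_1',1)\to(0,0,1)$$
consists of approximable operators $v_t$ that are bounded below.

So $(p\oplus e_Z)-v_t(v_t^*v_t)^{-1}v_t^*$ is a norm continuous path of projections in the C\*-algebra of approximable operators. Its endpoints are equivalent, and the last one is $p\oplus0$. ∎

**Proof of Proposition 4.** Let $E_i$ be the space of $e_i$, and let $U$ implement the equivalence.

*Step 1: block decomposition.* Choose a self-adjoint $a$ and an operator $u$, both of propagation at most some $r\ge1$, with $\|a-p\|<\eta$ and $\|u-U\|<\eta$. For small $\eta$, the projection $p'=1_{(1/2,\infty)}(a)$ is local and within $2\eta$ of $p$. So it is reduced over $Y$ and equivalent to $p$. Moreover $u$ maps $\operatorname{Ran}p'\oplus E_2$ bijectively onto $E_1$.

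Replace $p$ by $p'$, and $U$ by the polar part of $u(p'\oplus e_2)$. Both are now block diagonal with respect to the *$r$-components* of $Y$, the classes of points joined by chains in $Y$ with steps of length at most $r$.

Take $s$ from Lemma 2 and put $L=k(s+r)$. On the components of diameter at most $2L$, any orthonormal bases of the blocks of $p$ are uniformly localized. We may therefore discard these components and assume that all components have diameter greater than $2L$. Lemma 2 still holds with the same $s$.

*Step 2: matching.* The restriction of $U$ to $E_2$ is an approximable isometry. So there is an injective map $E_2\to E_1$ of some finite propagation $r'$.

Fix bases of $E_1,E_2$ consisting of vectors supported at single sites. By counting dimensions, any $j$ basis vectors of $E_2$ have at least $j$ basis vectors of $E_1$ within distance $r'$. Hall's marriage theorem for locally finite graphs gives an injection of the bases with displacement at most $r'$. Thus $e_1\sim e\oplus e_2$ with $e$ atomic, and
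$$p\oplus e_2\sim e\oplus e_2 .$$

*Step 3: cancelling.* Let $Z$ be a maximal $3L$-separated subset of $Y$. Every point of $Y$ is within $3L$ of $Z$, so $e_2\oplus e_3\sim e_Z^m$ for some atomic $e_3$ and some $m$. Hence $p\oplus e_Z^m\sim e\oplus e_Z^m$.

From each $z\in Z$, some $r$-chain in $Y$ leaves the ball $B(z,L)$. For $0\le i<k$, let $z_i$ be its first point at distance at least $i(s+r)$ from $z$. Then
$$i(s+r)\le|z_i-z|<i(s+r)+r<L .$$
The points $z_i$, over all $z$ and $i$, are therefore distinct and form an $s$-separated set $Z'$ with $e_{Z'}\sim e_Z^k$. Lemma 2 gives $p\sim p_0\oplus e_Z^k$ for some local projection $p_0$. Lemma 6 now gives $p\sim e$. ∎

## 5. The index obstruction

By Lemma 1 and (4), we may replace $P$ by a projection $p$ reduced over $Y$, and transport perturbed families along with it.

### The algebras

Let $Y_t$ be the $t$-neighbourhood of $Y$ in $\mathbb Z^d$, and put
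$$\mathcal B=\overline{\textstyle\bigcup_t\ell^\infty(Y_t)}\subset\ell^\infty(\mathbb Z^d).$$
This is a translation-invariant ideal. By continuity of K-theory, $K_1(\mathcal B)=0$, and $K_0(\mathcal B)$ is the group of bounded integer-valued functions supported in some $Y_t$.

The crossed product $\mathcal I=\mathcal B\rtimes\mathbb Z^d$ acts faithfully on $\ell^2(\mathbb Z^d)$. It is the closure of $\bigcup_t\mathcal A_t$, where $\mathcal A_t$ is the algebra of approximable operators on $\ell^2(Y_t)$. In particular $p\in M_N(\mathcal I)$.

For a locally closed $\mathbb Z^d$-invariant set $\Sigma\subset\mathbb R^d$, put
$$\mathcal J(\Sigma)=(C_0(\Sigma)\otimes\mathcal B)\rtimes\mathbb Z^d .$$
For each $j$ there is an exact sequence
$$0\to\mathcal J(\Sigma_j\setminus\Sigma_{j-1})\to\mathcal J(\Sigma_j)\to\mathcal J(\Sigma_{j-1})\to0.\tag{5}$$
The open $j$-cells are permuted freely. With $C$ running over representatives of the $\binom dj$ orbits, and $\mathcal K$ the compact operators,
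$$\mathcal J(\Sigma_j\setminus\Sigma_{j-1})\cong\bigoplus_C C_0(C)\otimes\mathcal B\otimes\mathcal K.\tag{6}$$
The subalgebras $C_0(C)\otimes\mathcal B$ are full corners of the summands. So this algebra has $K_{j+1}=0$ and $K_j=\bigoplus_CK_0(\mathcal B)$, with degrees taken modulo 2.

For $x\in\Sigma_j=-\Sigma_j$, represent $\mathcal J(\Sigma_j)$ on $\ell^2(\mathbb Z^d)$ by $\pi_x(f\otimes b)=f(X-x)b(X)$, with $\mathbb Z^d$ acting by the shifts $U_m$. These are the regular representations induced from the point evaluations at $(-x,0)$. The orbits of these points cover $\Sigma_j\times\mathbb Z^d$, so the $\pi_x$ are jointly faithful. We thus regard elements of $\mathcal J(\Sigma_j)$ as functions $\Sigma_j\to\mathcal K$.

If $f\in C_0(C)$ and $x$ lies in the cell $n-C$, then $\pi_x(f\otimes b)=f(n-x)b(n)\chi_n$. So restriction to that cell evaluates an element of $K_0(\mathcal B)$ at $n$. This proves:

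**(∗)** A class in $K_j(\mathcal J(\Sigma_j\setminus\Sigma_{j-1}))$ is zero if, for every open $j$-cell $C'$, its restriction to $K_j(C_0(C';\mathcal K))\cong\mathbb Z$ is zero.

**Lemma 7.** If $T$ is a perturbed family for $p$ on $\Sigma_j$, then $f(T)\in M_N(\mathcal J(\Sigma_j))\otimes\operatorname{End}\mathbb S$ for all $f\in C_0(\mathbb R)$. Here $f(T_x)$ is extended by zero off $\operatorname{Ran}p\otimes\mathbb S$.

*Proof.* It suffices to treat the resolvents $(T_x\pm i)^{-1}$. Let $A_x$ be a matrix entry of one of them, viewed as an operator on $\ell^2(Y)$. It is bounded and uniformly continuous in $x$. By (3), both $|X-x|A_x$ and $|X-x|A_x^*$ are uniformly bounded.

So $A_x$ is a uniform limit of the cutoffs $\phi(X-x)A_x\phi(X-x)$ with $\phi\in C_c(\mathbb R^d)$. Such a cutoff equals the finite sum $\pi_x(\sum_mF_mU_m)$, where
$$F_m(z)(n)=\phi(z)\,\phi(z-m)\,(A_{n-z})_{n,n-m}.$$
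Uniform continuity gives $F_m\in C_c(\Sigma_j;\mathcal B)$. ∎

### Two quoted results

**(K1)** (The spectral picture of K-theory; see [Tr].) A \*-homomorphism $\varphi:C_0(\mathbb R)\to M_N(\mathcal J)\otimes\operatorname{End}\mathbb S$, graded if $d$ is even, defines a class in $K_d(\mathcal J)$. This class is natural in $\mathcal J$ and homotopy invariant. When $\varphi$ is the functional calculus of an unbounded Kasparov $(\mathbb C,\mathcal J)$-module, it is the class of that module. For odd $d$ it is the class of the unitary $1+\varphi(e^{2\pi ig}-1)$, for any continuous real $g$ with $g(-\infty)=0$ and $g(\infty)=1$.

**(K2)** (Dirac–dual Dirac for $\mathbb Z^d$ [Ka].) The Bott element $[C_0(\mathbb R^d;\mathbb S),\sigma\cdot z]\in KK_d^{\mathbb Z^d}(\mathbb C,C_0(\mathbb R^d))$ is invertible. Hence, for every $\mathbb Z^d$-C\*-algebra $\mathcal B$, the Kasparov product with its descent is an isomorphism
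$$\operatorname{Ind}:K_0(\mathcal B\rtimes\mathbb Z^d)\to K_d\big((C_0(\mathbb R^d)\otimes\mathcal B)\rtimes\mathbb Z^d\big).$$
The nonseparable case follows from the separable one by inductive limits.

### The obstruction is complete

By Lemma 7 and (K1), a perturbed family $T=D+W$ on $\Sigma_j$ has a class $[T]\in K_d(\mathcal J(\Sigma_j))$. The homotopy $D+tW$ shows that $[T]$ is the restriction $[D]|_{\Sigma_j}$. If $T$ is gapped, then $f(T/t)\to0$ in norm as $t\downarrow0$, so $[T]=0$.

The descended Bott element is the module $\mathcal J(\mathbb R^d)\otimes\mathbb S$, with $\mathcal I$ acting by left multiplication. Its operator $\sigma\cdot z$ becomes $\sigma\cdot(X-x)$ under $\pi_x$. Since $[X_i,p]\in M_N(\mathcal I)$, the product with $[p]$ is represented by the compression to $p$, that is, by the Grassmann connection. Thus
$$\operatorname{Ind}[p]=[D].$$

**Proposition 8.** If $[D]|_{\Sigma_{d-2}}=0$, then $p$ has an exponentially localized basis.

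*Proof.* By (6), $K_d(\mathcal J(\Sigma_{d-1}\setminus\Sigma_{d-2}))=0$. So (5) gives $[D]|_{\Sigma_{d-1}}=0$.

By (5) and (6) with $j=d$, the class $[D]$ comes from $K_d(C_0(C)\otimes\mathcal B)$, where $C$ is an open cube. It therefore comes from $K_d(C_0(\mathbb R^d)\otimes\mathcal B)$ under the inclusion into $\mathcal J(\mathbb R^d)$.

By Bott periodicity, this last group is generated by the classes of $f\mapsto f(\sigma\cdot z)\otimes e$, with $e$ a projection in $\mathcal B$. The image of such a class in $K_d(\mathcal J(\mathbb R^d))$ is $\operatorname{Ind}[e]$. Since $\operatorname{Ind}$ is injective,
$$[p]=[e_1]-[e_2]\quad\text{in }K_0(\mathcal I),$$
with $e_1,e_2$ atomic over some $Y_t$.

After enlarging $t$, this equality holds in $K_0(\mathcal A_t)$. Adding copies of the unit of $\mathcal A_t$ to both $e_i$ gives $p\oplus e_2\sim e_1$. Moving basis vectors by at most $t$, we may take the $e_i$ to be atomic over $Y$. Now apply Proposition 4 and (2). ∎

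A gapped perturbed family has class zero. So Proposition 8 gives (c)⇒(a), and **Theorem A is proved.**

## 6. Dimensions two and three

**Proof of Theorem B(2).** The index of $D_x^+=P((X_1-x_1)+i(X_2-x_2))P$ is unchanged by bounded perturbations. So it is independent of $x$, is preserved under (4), and vanishes if (c) holds.

Conversely, this index is the restriction of $[D]|_{\Sigma_0}$ to the vertex $x$. If it vanishes, then $[D]|_{\Sigma_0}=0$ by (∗), and Proposition 8 applies. ∎

Now let $d=3$. For bounded self-adjoint perturbations $T,T'$ of $D_0$, the spectral flow $\operatorname{sf}(T,T')$ is the net number of eigenvalues passing from $(-\infty,0)$ to $[0,\infty)$ along a norm continuous path of such perturbations. It is independent of the path, additive, and zero along invertible paths [BLP]. Along the straight path, eigenvalues move by at most $w=\|T-T'\|$, so
$$|\operatorname{sf}(T,T')|\le\operatorname{rank}1_{[-w,w]}(T).\tag{7}$$

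**Proof of Theorem B(1).**

*Necessity.* Theorem A gives a gapped perturbed family $T=D+W$ on $\Sigma_1$. As $\Sigma_1$ is connected, $c=\operatorname{sf}(D_0,T_x)$ does not depend on $x$.

Any $y\in\mathbb R^3$ is within distance 1 of some $x\in\Sigma_1$. With $w=1+\sup\|W_x\|$, (7) gives
$$|h(y)-c|\le\operatorname{rank}1_{[-w,w]}(D_y).$$
By Lemma 3, the right side is bounded in $y$, and it vanishes when $\rho(y)^2>w^2+\kappa^2$.

*Sufficiency.* Choose integers $c$ and $m\ge1$, and a number $r\ge\sqrt{1+\kappa^2}$, such that $|h-c|\le m$ everywhere and $h=c$ on $\{\rho>r\}$. Put $\Lambda=3rm$. For each vertex $v\in\Sigma_0$ we construct a self-adjoint $T_v$ with
$$\|T_v-D_v\|\le\Lambda+r+1,\qquad|T_v|\ge1,\qquad\operatorname{sf}(D_0,T_v)=c.\tag{8}$$

If $\rho(y)>r$ for some $y$ with $|y-v|\le\Lambda$, take $T_v=D_y$. Then (8) holds by Lemma 3(i).

Otherwise, Lemma 3(iii) shows that $D_v$ has an eigenvalue within $r$ of each of the points $\pm3r,\pm6r,\dots,\pm3mr$. So it has at least $m$ positive and $m$ negative eigenvalues in $[-\Lambda-r,\Lambda+r]$. Keeping an eigenbasis fixed, replace every eigenvalue in this interval by $+1$ or $-1$. Since $|c-h(v)|\le m$, the signs can be chosen so that the number of nonnegative eigenvalues changes by $c-h(v)$. The resulting operator satisfies (8).

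Interpolate $W_v=T_v-D_v$ linearly along the edges. This gives a perturbed family $T$ on $\Sigma_1$. Transport it to the reduced projection of §5.

In (K1), take $g=0$ on $(-\infty,-1]$ and $g=1$ on $[1,\infty)$. Then $[D]|_{\Sigma_1}$ is the class of $u_x=e^{2\pi ig(T_x)}$, and $u_v=1$ at every vertex. So $u$ defines a class in $K_1(\mathcal J(\Sigma_1\setminus\Sigma_0))$.

Its restriction to an edge $[v,v']$ is the winding number of $\det u_x$. This equals $\operatorname{sf}(T_v,T_{v'})=c-c=0$. By (∗) the class vanishes, and Proposition 8 applies. ∎

**Proof of Corollary C.** Let $\Theta$ be the antiunitary. For $d=1$, condition (c) is empty. For $d=2$, $\Theta$ conjugates $D_x^+$ to its adjoint, so the index is zero.

For $d=3$, let $\theta$ be $i\sigma_2$ times complex conjugation on $\mathbb C^2$. It anticommutes with all three Pauli matrices. So $\Theta\otimes\theta$ conjugates $D_x$ to $-D_x$ for every $x$. Hence
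$$h(x)=\operatorname{sf}(-D_0,-D_x)=-h(x)+\dim\ker D_x-\dim\ker D_0 .$$
By Lemma 3, $\dim\ker D_x$ is bounded, and it vanishes where $\rho(x)>\kappa$. Theorem B applies.

For $H=-\Delta+V$, the spectral projection is local by the Combes–Thomas estimate. It satisfies the trace bound because $P\le Ce^{-H}$ and $e^{-H}$ has a bounded kernel. Take $\Theta$ to be complex conjugation. ∎

### Chern numbers do not suffice in dimension three

Let $p_+$ be a periodic local projection on $\ell^2(\mathbb Z^2;\mathbb C^2)$ of Chern number one, such as a Fermi projection of the Haldane model. Let $p_-$ be its complex conjugate. Stack layers $P=\bigoplus_{j\in\mathbb Z}P_j$ with $P_j\in\{p_+,p_-,0,1\}$, and let $c_j$ be the Chern number of $P_j$.

On layer $j$ we have $D_x=D'+(j-x_3)\sigma_3$, where the planar operator $D'$ anticommutes with $\sigma_3$. So $D_x^2=D'^2+(j-x_3)^2$ there. Eigenvalues cross zero only at $x_3=j$, and their net number is the index of $D'^+$ up to sign. Thus $h$ is constant between consecutive layers and, up to a global sign, jumps by $c_j$ across layer $j$. Theorem B has two consequences.

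- If every layer is $p_+$ or $p_-$, an exponentially localized basis exists if and only if $\sup_{m\le n}|c_m+\dots+c_n|<\infty$. For independent fair signs this fails almost surely. Yet this is an ergodic gapped system whose three Chern numbers per unit volume vanish: two because $[X_3,P]=0$, and the third by the law of large numbers.
- One Chern layer with all other layers $0$ has no such basis, although $h$ is bounded. So the condition on $\{\rho>r\}$ is needed. One Chern layer with all other layers $1$ does have such a basis.

## 7. The sharp threshold

**Proof of Theorem D.** Put $\|\psi\|_\gamma=\|G(|X-\gamma|)^{1/2}\psi\|$. Doubling implies that $G$ grows at most polynomially and that $G(t+t')\le C\max(G(t),G(t'))$. By the Schur test, a local operator is therefore bounded for $\|\cdot\|_\gamma$, uniformly in $\gamma$. Also
$$\|\psi\|_\gamma^2\le C\big(\|\psi\|_0^2+G(|\gamma|)\|\psi\|^2\big).\tag{9}$$

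*A sparse localized family.* Let $V$ be a local equivalence from $P$ to a projection reduced over $Y$. For unit vectors $\psi\in\operatorname{Ran}P$,
$$\operatorname{dist}(x,Y)\le\||X-x|V\psi\|\le\||X-x|\psi\|+C .$$
Since $P$ has no voids, every point lies within a fixed distance $t$ of $Y$.

Take an integer $L\ge s+2t$, with $s$ from Lemma 2, and choose a point of $Y$ within $t$ of each point of $L\mathbb Z^d$. Lemma 2 then gives a local isometry $J:\ell^2(L\mathbb Z^d)\to\operatorname{Ran}P$. The vectors $g_\gamma=J\delta_\gamma$ satisfy $\|g_\gamma\|_\gamma\le C$.

The projection $P-JJ^*$ is local. Gram–Schmidt applied to its columns gives a countable orthonormal basis $(f_i)$ of its range, with each $\|f_i\|_0$ finite.

*Allocating centres.* By doubling, $\sum_{\gamma\in L\mathbb Z^d}1/G(|\gamma|)=\infty$. Choose disjoint sets $\Gamma_i\subset L\mathbb Z^d$ such that
$$\sum_{\gamma\in\Gamma_i}\frac1{G(|\gamma|)}=\infty,\qquad G(|\gamma|)\ge\|f_i\|_0^2\quad\text{for }\gamma\in\Gamma_i .$$
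To do so, split the lattice into finite blocks, each contributing at least 1 to the sum. Assign infinitely many blocks to each $i$, then discard finitely many points for each $i$. If $\gamma$ lies in no $\Gamma_i$, put $\psi_\gamma=g_\gamma$.

*Absorbing $f_i$.* Fix $i$, and list $\Gamma_i=\{\gamma_1,\gamma_2,\dots\}$ by nondecreasing norm. Put $b_j=G(|\gamma_j|)^{-1/2}$ and $a_j=(1-b_j^2)^{1/2}$. Starting from $w_0=f_i$, define
$$\psi_{\gamma_j}=a_jg_{\gamma_j}+b_jw_{j-1},\qquad w_j=-b_jg_{\gamma_j}+a_jw_{j-1}.$$
By induction, $\psi_{\gamma_1},\dots,\psi_{\gamma_j},w_j$ is an orthonormal basis of $F_j=\operatorname{span}(f_i,g_{\gamma_1},\dots,g_{\gamma_j})$.

For $\phi\in F_j$ and $n>j$,
$$\langle w_n,\phi\rangle=a_{j+1}\cdots a_n\langle w_j,\phi\rangle .$$
This tends to zero as $n\to\infty$, because $\sum b_n^2=\infty$. So the $\psi_{\gamma_j}$ form an orthonormal basis of $\overline{\bigcup_jF_j}$. Taking all $i$ together, $(\psi_\gamma)_{\gamma\in L\mathbb Z^d}$ is an orthonormal basis of $\operatorname{Ran}P$.

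*Localization.* We have $w_{j-1}=\alpha f_i+J\xi$, where $|\alpha|\le1$, $\|\xi\|\le1$, and $\xi$ is supported in $\{|n|\le|\gamma_j|\}$. Hence $\|w_{j-1}\|_0^2\le CG(|\gamma_j|)$. By (9), $b_j\|w_{j-1}\|_{\gamma_j}\le C'$. These constants depend on neither $i$ nor $j$, so $\sup_\gamma\|\psi_\gamma\|_\gamma<\infty$. ∎

### An obstructed insulator in every dimension $d\ge2$

The insulator $P=p_+\otimes1_{\ell^2(\mathbb Z^{d-2})}$ is periodic, so it has no voids. Let $\tau(T)$ be an invariant mean of $n\mapsto\operatorname{tr}T_{nn}$. Then $\tau(ST)=\tau(TS)$ for local operators between atomic spaces. The number $\tau([PX_1P,PX_2P])$ is a nonzero multiple of the Chern number of $p_+$.

Suppose $V$ were a local unitary from an atomic space onto $\operatorname{Ran}P$. Then $V^*X_jV=X_j+A_j$ with $A_j$ local, and
$$V^*[PX_1P,PX_2P]V=[X_1,A_2]-[X_2,A_1]+[A_1,A_2].$$
The first two terms have zero diagonal blocks, and the third is a commutator of local operators. So $\tau$ of the right side is zero, a contradiction. Thus $P$ has no exponentially localized basis, although by Theorem D it has a $(d/2)$-localized one.
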